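# On the absence of a second logarithm in Fourier sampling and the optimal RIP in levels

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper has two aims. The first is to determine how many random rows of the Discrete Fourier Transform are needed for the Restricted Isometry Property (RIP). We prove that $O(s\log N)$ rows suffice, for every length $N$ and every sparsity $s$. This is the conjectured optimal order. The best previous bound, $O(s\log s\log(N/s))$, is sharp for the Hadamard transform, so our proof has to use the arithmetic of the cyclic group. The second aim is to determine how many Fourier samples give the RIP in levels for Haar wavelets, and where to place them. We show that one logarithm in each frequency band is enough.

## 1 Introduction

Compressed Sensing (CS) began with the work of Candès, Romberg & Tao [7] and Donoho [11]. Its motivating example was the recovery of a sparse vector from a few of its Fourier coefficients, as in Magnetic Resonance Imaging. The usual route to uniform recovery is the RIP. Since [8, 17] it has been expected that $O(s\log N)$ random Fourier coefficients give the RIP of order $s$, but the known bounds contain further logarithms.

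Bastounis & Hansen [2] observed that imaging problems are sparse in a structured way, and proposed the RIP in levels to reflect this. They ended by asking how many Fourier samples this property requires for wavelets, and how they should be distributed. With a single level, their question contains the problem above. We settle that problem, and then answer their question for Haar wavelets.

### 1.1 Compressed sensing with Fourier measurements

For $x\in\mathbb C^N$ and $\xi,\omega\in\mathbb Z_N$, write
$$\chi_\xi(\omega)=\exp(2\pi i\xi\omega/N),\qquad \hat x=\sum_\xi x_\xi\chi_\xi .$$

**Definition 1.1 (RIP and RIP in levels).** The RIP constant $\delta_s$ of a matrix $A$ is the least $\delta$ for which
$$\big|\|Ax\|_2^2-\|x\|_2^2\big|\le\delta\|x\|_2^2$$
whenever $x$ has at most $s$ non-zero entries. If the coordinates are divided into levels $\mathbf M$, the constant $\delta_{\mathbf s,\mathbf M}$ of [2] is defined in the same way, using vectors with at most $s_l$ non-zero entries in level $l$.

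## 2 The second logarithm

### 2.1 Earlier work

For fixed $\delta$, the following numbers of random Fourier rows are known to suffice.

| Source | Order of $m$ |
|---|---|
| Candès & Tao [8] | $s\log^6N$ |
| Rudelson & Vershynin [17] | $s\log^2 s\,\log N\,\log(s\log N)$ |
| Cheraghchi, Guruswami & Velingker [10] | $s\log^3s\,\log N$ |
| Bourgain [5] | $s\log s\,\log^2N$ |
| Haviv & Regev [14] | $s\log^2s\,\log N$ |
| Burstein, Iosevich & Krause [6] | $s\log(2s)\log(2eN/s)$ |

All of these arguments also apply to the Hadamard matrix. For that matrix the last bound is optimal over a wide range of $s$, by Błasiok, Lopatto, Luh, Marcinek & Rao [3]. The obstruction is the large number of subgroups of $\mathbb Z_2^n$.

For the RIP in levels with Fourier samples and Haar wavelets, Li & Adcock [16] gave a sufficient condition with five logarithmic factors.

### 2.2 Why is the second logarithm absent for the Fourier transform?

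The following outline is informal. Let $\|x\|_1\le1$. Earlier proofs describe the set $\{|\hat x|\ge r\}$ with about $r^{-2}\log s\log N$ bits, and we need $r^{-2}\log N$. The saving has three sources.

1. A support with additive structure contains long sequences $\xi_{j+1}=3\xi_j+\tau_j$ that are cheap to describe. In a cyclic group their characters are lacunary, and so behave almost independently. This fails in $\mathbb Z_2^n$.
2. If the support has little additive structure, sampling errors spread out in frequency and can be filtered away.
3. Sampling errors made on the two sides of the Fourier transform are almost never large on the same vector.

## 3 Main results

Throughout, $C$ and $c$ denote positive absolute constants, $N\ge2$ and $0<\delta,\eta\le1/2$.

**Theorem 3.1.** *Let $1\le s\le N$, and let $\omega_1,\dots,\omega_m$ be independent and uniform in $\mathbb Z_N$. If*
$$m\ge C\delta^{-5}s\log(N/\eta),$$
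*then with probability at least $1-\eta$ the matrix $m^{-1/2}(\chi_\xi(\omega_i))_{i,\xi}$ satisfies $\delta_s\le\delta$. The same holds for the Fourier transform on $\mathbb Z_n^d$, with $N=n^d$ and $C$ depending on $d$.*

The order $s\log N$ cannot be lowered. Every matrix with the RIP has at least $cs\log(N/s)$ rows [12], which settles the range $s\le N^{1-\varepsilon}$. Random Fourier sampling also needs $cs\log N$ rows whenever $s$ divides $N$ [1].

Theorem 3.1 follows from an inequality that holds for all vectors.

**Theorem 3.2.** *Let $\omega_1,\dots,\omega_m$ be independent with law $\rho$ on $\mathbb Z_N$, where $\rho(\omega)\le B/N$ for all $\omega$. With probability at least $1-\eta$, every $x\in\mathbb C^N$ satisfies*
$$\Big|\frac1m\sum_{i=1}^m|\hat x(\omega_i)|^2-\int|\hat x|^2d\rho\Big|\le\delta\|x\|_2^2+C_B\,\delta^{-4}\,\frac{\log(N/\eta)}m\,\|x\|_1^2 .$$

Now let $N=2^J$, and let $U$ be the unitary matrix $\mathrm{DFT}\cdot\mathrm{DWT}^{-1}_{\rm Haar}$. For $0\le l<J$, level $l$ consists of the $2^l$ wavelets at scale $l$. The constant vector forms one further level. Index the rows by $-N/2<\omega\le N/2$, and define the bands $W_k=\{2^{k-1}<|\omega|\le2^k\}$ for $0\le k<J$.

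**Theorem 3.3.** *Form $A$ from the row $\omega=0$ of $U$ and, for each $k$, either all rows in $W_k$, or $m_k$ independent uniform rows from $W_k$ multiplied by $\sqrt{|W_k|/m_k}$, where*
$$m_k\ge C\delta^{-5}\Big(\sum_l2^{-|k-l|/2}s_l\Big)\log(2^{k+1}/\eta).$$
*Then $\delta_{\mathbf s,\mathbf M}\le\delta$ with probability at least $1-\eta$.*

**Remark 3.4.** For fixed $\delta$ and $\eta$, the total number of samples is $O(\sum_ls_l\log2^{l+1})$ when all $s_l\ge1$. Conversely, any matrix with $\delta_{2\mathbf s,\mathbf M}\le1/2$ has at least $c\sum s_l\log(2^l/s_l)$ rows, the sum being over the levels with $s_l\le2^l/4$. Thus Theorem 3.3 is optimal among all linear measurements when $s_l\le2^{(1-\varepsilon)l}$.

## 4 Conclusions and open problems

Random Fourier sampling needs a single logarithm, both for the RIP and in each band for the RIP in levels. In this respect it is strictly better than Hadamard sampling. Two questions remain.

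- Can $\delta^{-5}$ be replaced by $\delta^{-2}$? We have not tried to optimise this dependence or the constants.
- What is the correct number of rows for an arbitrary finite abelian group?

## 5 Proofs

We first reduce the theorems to a statement about describing Fourier transforms, Proposition 5.4. Its proof occupies Sections 5.4–5.8.

### 5.1 Notation and tools

Let $G=\mathbb Z_N$. Integrals without a stated measure use the uniform probability $\nu$ on $G$. Put $\mu_S=1_S/|S|$ and $\mathcal E(S)=\int|\hat1_S|^4$. A number is *dyadic* if it is an integer power of $2$.

Entropy $H$, mutual information $I$, relative entropy $\mathrm{KL}$ and code lengths use natural logarithms. A measure on $G$ of mass less than one is completed to a probability by a symbol $*$, with $\chi_*=0$.

For $K\ge2$, a *$K$-cell at scale $s$* is a set $P\subset G$ with $|P|\ge s/K$ and $|P-P|\le K|P|$. We use the following known facts.

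* **(T1)** If $|S|\le s$ and $\mathcal E(S)\ge s^3/K$, then $S$ contains a $K^C$-cell (Balog–Szemerédi–Gowers). A $K$-cell satisfies $|iP-jP|\le K^{i+j}|P|$ for iterated sumsets (Plünnecke–Ruzsa). See [20].
* **(T2)** If $P\subset\mathbb Z$ and $|P+P|\le K|P|$, then $P$ lies in a $2$-proper progression of rank at most $K^C$ and size at most $\exp(K^C)|P|$ [9, 21].
* **(T3)** If $P\subset\mathbb Z^d$ and $|P+P|\le K|P|$, then at least $K^{-C}|P|$ of its points lie in an affine subspace of dimension at most $C\log K$ [13].
* **(T4)** If $\Pi_1,\dots,\Pi_n$ are i.i.d. orthogonal projections on $\mathbb C^N$ with $\|\mathbb E\Pi_1\|\le p$, then $\mathbb P(\|\sum\Pi_k\|\ge n/4)\le N(4ep)^{n/4}$ [22].
* **(T5)** An event of $P$-probability at least $1/2$ has $Q$-probability at least $\exp(-2\,\mathrm{KL}(P\|Q)-2)$.

**Lemma 5.1.** *Let $K\le(\log N)^c$. There is a list of $N^{C\log K}$ sets such that, for every $K$-cell $P$, some member has size at most $e^{\sqrt{\log N}}|P|$ and contains $K^{-C}|P|$ points of $P$.*

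*Proof.* Regard $P$ as a subset of $[0,N)$, which at most doubles its sumset. By (T2) it lifts, with the same doubling, to a box of at most $e^{\sqrt{\log N}}|P|\le N^2$ lattice points. Let $V$ be the affine span of the points given by (T3). The image in $\mathbb Z$ of the part of the box lying in $V$ is determined by the side lengths, by $C\log K$ lifted points spanning $V$, and by their images in $[0,N)$. There are $N^{C\log K}$ choices. ∎

### 5.2 Schemes

**Definition 5.2 (Scheme).** Let $x$ be a random vector on a finite probability space. A *scheme* for $x$ consists of:

- random variables $Z_\lambda$, one for each dyadic *time* $\lambda>0$, each of which determines the earlier ones;
- functions $g_{\lambda,\ell}$ on $G$ determined by $Z_\lambda$, one for each dyadic *exponent* $\ell\ge1$.

Its cost and errors are
$$\mathrm{cost}=\sum_\lambda\frac{H(Z_\lambda)}\lambda,\qquad \mathrm{err}_\ell=\sum_\lambda\frac1\lambda\,\mathbb E\,\nu\{|\hat x-g_{\lambda,\ell}|^2>\ell/\lambda\}.$$

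When $\|x\|_1\le1$ we may take $|g_{\lambda,\ell}|\le1$, and the zero function makes no error at times $\lambda\le\ell$. Three rules follow from the definition.

* **(S1)** Revealing information of expected code length $h_\lambda$ at each time $\lambda$ costs at most $2\sum h_\lambda/\lambda$.
* **(S2)** Using the data of time $B\lambda$ at time $\lambda$ multiplies cost and errors by $B$, and improves the threshold to $\ell/(B\lambda)$. Hence, if $\sum b_j\le1$, the vector $\sum a_jx_j$ has a scheme of cost at most $2\sum|a_j/b_j|^2\,\mathrm{cost}_j$, and likewise for each error.
* **(S3)** *Oversampling by $B$*, that is, using $g_{B\lambda,B\ell}$ at time $\lambda$, multiplies the cost by $B$ and replaces $\mathrm{err}_\ell$ by $B\,\mathrm{err}_{B\ell}$.

Consider the numbers $T$ with the following property: for every real $s\in[1,N]$ and every random set $S$ with $|S|\le s$, the vector $1_S/s$ has a scheme of cost at most $T$ with $\mathrm{err}_\ell\le e^{-\ell}/s$ for all $\ell$. Let $\Theta$ be one plus their infimum. It is finite, since $S$ can be revealed at time $1$.

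**Lemma 5.3.** *A random $s$-sparse vector with $\|x\|_2^2\le a/s$ has a scheme of cost at most $Ca\Theta$ with $\mathrm{err}_\ell\le Cae^{-\ell}/s$.*

*Proof.* By (S2) we may assume $a=1$ and $x\ge0$. The binary expansion of $sx$ gives
$$x=\sum_{j\in\mathbb Z}2^{-|j|}\,1_{S_j}/s_j,\qquad |S_j|\le s_j=s\min(1,4^{-j}).$$
Oversample the scheme for $1_{S_j}/s_j$ by about $C(1+|j|)$, and apply (S2) with $b_j=c2^{-|j|/2}$. ∎

**Proposition 5.4.** $\Theta\le C\log N$.

The next lemma is an entropy increment argument. In it, $X$ denotes the sample point of the finite space.

**Lemma 5.5.** *Let $Y_1,Y_2$ be random objects jointly distributed with $X$, and let $w_1,w_2\ge0$. There are increasing variables $Z_\lambda$, $\lambda\ge1$, of cost at most $2\sum w_iI(Y_i;X)$ with the following property. If $\varphi(Y_i)$, centred, is subgaussian with variance proxy $v$ on an atom of $Z_\lambda$, then on that atom*
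$$\mathbb P\big(\mathbb E[\varphi|X]-\mathbb E[\varphi|Z_\lambda]\ge r\big)\le e\cdot\exp(-w_i\lambda r^2/2v).$$

*Proof.* Start from a constant $Z_{1/2}$. Let $Z_\lambda$ minimise $H(Z)/\lambda+\sum w_iI(Y_i;X|Z)$ among refinements of $Z_{\lambda/2}$. The cost bound follows by telescoping.

Let $\mathcal B$ be an event of conditional probability $p$ in an atom. Refining by $\mathcal B$ gives no improvement. So on that atom
$$w_i\,p\,\mathrm{KL}(\mathrm{law}(Y_i|\mathcal B)\,\|\,\mathrm{law}(Y_i))\le w_iI(Y_i;1_{\mathcal B})\le p\log(e/p)/\lambda .$$
For the event in the statement, this relative entropy is at least $r^2/2v$. ∎

### 5.3 Proofs of Theorems 3.1, 3.2 and 3.3

*Proof of Theorem 3.2.* Step II adapts the entropic descent of [6], and Step III follows the decomposition by amplitudes in [5, 14]. Constants may depend on $B$.

**Step I: descriptions.** Let $x$ be a random $s$-sparse vector with finitely many values and $\|x\|_2^2\le1/s$. Put $f=\hat x$, and take the scheme given by Lemma 5.3 and Proposition 5.4.

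Replace all the $g_{\lambda,\ell}$ by the conditional median of $f$ given $Z_\lambda$, taken in real and imaginary parts. This triples the distances and doubles the probabilities, at most. Then apply (S2) with a factor of about $C\log(1/\delta)$.

Set $\lambda_k=4^k$ and $\psi(u)=(e^u-e)_+$. We obtain variables $Z_k$, and functions $g_k$ determined by $Z_k$, with $|g_k|\le1$, $g_0=0$ and
$$\sum_{k\ge0}\frac{H(Z_k)}{\lambda_k}\le\frac{C\log N}\delta,\qquad\sum_{k\ge0}\frac1{\lambda_k}\mathbb E\int\psi(\lambda_k|f-g_k|^2)\,d\rho\le\frac{\delta^4}s .$$
Define integers by $n_{-1}=0$ and
$$n_k=2n_{k-1}+2\lceil-\log\mathbb P(Z_k)\rceil+\Big\lceil m\int\psi(\lambda_k|f-g_k|^2)\,d\rho\Big\rceil+C.$$
Let $\mathcal D_k=(Z_k,n_0,\dots,n_k)$ and $\mathcal N=\sum n_k/\lambda_k$. Since $n_k\ge\frac12\sum_{j\le k}n_j$,
$$\sum_k\sum_{\mathcal D_k}e^{-n_k}\le1,\qquad \mathbb E\mathcal N\le C\delta^{-1}\log N+C\delta^4m/s. \tag{5.1}$$
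From now on these descriptions are fixed, and probabilities refer to the $\omega_i$.

**Step II: exceptional points.** Let
$$b=\sup\{|f-g_k|:\lambda_k|f-g_k|^2\ge256\},\qquad \sup\emptyset=0.$$
Then $m\int b^2d\rho\le\mathcal N$. We claim that, with probability at least $1-e^{-t}$, every value of $x$ satisfies
$$\sum_ib(\omega_i)^2\le C(\mathcal N+\log N+t). \tag{5.2}$$

Note that $g_k\to f$ on the support of $\rho$. If $b(\omega_i)\in[r,2r)$ with $r$ dyadic, let $k$ be the last index with $|f-g_k|(\omega_i)\ge r/2$. We say that $i$ has *type* $(k,r)$. In that case $\omega_i$ lies in
$$\Gamma_{k,r}=\bigcup_{j\le k,\ \lambda_jr^2\ge64}\{|g_j-g_{k+1}|>r/2\}.$$
These sets are determined by $\mathcal D_{k+1}$, and Markov's inequality gives $\sum_rm\rho(\Gamma_{k,r})\le Cn_{k+1}$.

For a probability $\pi$ on $G\times\{\pm2,\pm2i\}$, let $\hat\pi$ be the mean of $\theta\chi_\xi$ under $\pi$. We have $f=\hat p$ for some such $p$. At stage $k$, let $\pi$ minimise the relative entropy to the uniform measure subject to two families of convex constraints:

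- $m\int\psi(\lambda_j|\hat\pi-g_j|^2)\,d\rho\le n_j$ for all $j\le k$;
- $|\hat\pi(\omega_i)-g_{k_i+1}(\omega_i)-r_iy_i|\le r_i/32$ for all $i\in J$.

Here $J$ is initially empty, $(k_i,r_i)$ is the type of $i$, and $y_i$ is taken from a fixed $\frac1{32}$-net of the unit disc so that $p$ is feasible. While some $i$ of type $(k,r)$ has $|\hat\pi-f|(\omega_i)>r/4$, add it to $J$ and minimise again. Let $\pi_k$ be the final measure of stage $k$.

Each addition moves $\hat\pi(\omega_i)$ by at least $r/8$. By the Pythagorean inequality for relative entropy and Pinsker's inequality, it raises the minimum by at least $cr^2$. The minimum never exceeds $\log4N$, so $\sum_{i\in J}r_i^2\le C\log N$.

Put $\phi_k=\frac12(\lambda_k|\hat\pi_k-g_k|^2-1)_+$. An index of type $(k,r)$ outside $J$ has $\phi_k(\omega_i)\ge\lambda_kr^2/64$. The first constraint gives $m\int(e^{\phi_k}-1)\,d\rho\le n_k$.

Now fix $\mathcal D_{k+1}$ and any set $J$ with labels $(k_i,r_i,y_i)$, $k_i\le k$. Then $\phi_k$ depends only on $(\omega_i)_{i\in J}$; set it to zero if the constraints are infeasible. Hence
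$$\mathbb E\Big[\prod_{i\in J}1_{\Gamma_{k_i,r_i}}(\omega_i)\,\exp\sum_{i\notin J}\phi_k(\omega_i)\Big]\le e^{n_k}\prod_{i\in J}\rho(\Gamma_{k_i,r_i}).$$
The sum of the right-hand side over all labelled sets is at most $e^{Cn_{k+1}}$. By (5.1), with probability at least $1-e^{-t}$ we have $\sum_{i\notin J}\phi_k(\omega_i)\le Cn_{k+1}+t$ in every case that occurs. Dividing by $\lambda_k$ and summing over $k$ proves (5.2).

**Step III: the remaining points.** At each $\omega$, let $k$ be the first index with $\sqrt{\lambda_k}|g_k|\ge16/\delta$, and set
$$\tilde f=\min\big(|g_k|,\ 64/(\delta\sqrt{\lambda_k})\big).$$
Set $\tilde f=0$ if there is no such index. The bounds $|f-g_j|\le16/\sqrt{\lambda_j}+b$, used with $j=k-1$ and $j=k$, give $\big||f|-\tilde f\big|\le\delta\tilde f+b$.

Moreover $\tilde f^2=\sum h_k$, where $h_k$ is determined by $\mathcal D_k$ and $0\le h_k\le C/(\delta^2\lambda_k)$. By Bernstein's inequality and (5.1), with probability at least $1-2e^{-t}$ all of these functions satisfy
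$$\Big|\sum_ih_k(\omega_i)-m\!\int\! h_k\,d\rho\Big|\le\delta m\!\int\! h_k\,d\rho+C\delta^{-3}\frac{n_k+t}{\lambda_k}.$$
Let $Q(x)$ be the difference in the statement of the theorem. We have shown that, outside an event of probability $3e^{-t}$, every value of $x$ with $\mathcal N\le2\mathbb E\mathcal N$ satisfies
$$|Q(x)|\le C\delta/s+C\delta^{-4}(\log N+t)/m. \tag{5.3}$$

**Step IV: uniformity.** Fix a finite set of $s$-sparse vectors with $\|x\|_2^2\le1/s$. Let $\mathcal F$ be the event that one of them violates (5.3). Apply Steps I–III to the law of the first violating vector, conditional on $\mathcal F$. Markov's inequality for $\mathcal N$ gives $\mathbb P(\mathcal F)/2\le3e^{-t}$. By density, (5.3) holds for all such vectors with probability at least $1-6e^{-t}$.

Put $\Lambda=\delta^{-4}(\log N+t)/m$ and $s_0=\lceil\delta/\Lambda\rceil$, and take $s=\min(2s_0,N)$. Cut an arbitrary $x$ into blocks of $s_0$ entries in decreasing order of size. This gives
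$$|Q(x)|\le C(\delta+s_0\Lambda)\big(\|x\|_2+\|x\|_1/\sqrt{s_0}\big)^2\le C\delta\|x\|_2^2+C\Lambda\|x\|_1^2.$$
It remains to rescale $\delta$ and take $t=\log(6/\eta)$. ∎

The next two proofs use an elementary fact, obtained by summing by parts twice. If $\varphi$ is supported in $(-\frac12,\frac12)$ and $\alpha\in\mathbb R$, then the function $\varphi(\omega/n)e^{i\alpha\omega}$, $|\omega|\le n/2$, on $\mathbb Z_n$ equals $\hat y$ with $\|y\|_1\le C\|\varphi\|_{C^2}$.

*Proof of Theorem 3.1.* For $d=1$, use Theorem 3.2 and $\|x\|_1^2\le s\|x\|_2^2$.

For general $d$, choose distinct primes $N_1,\dots,N_d\in[4n,C_dn]$, so that $\prod\mathbb Z_{N_j}$ is cyclic. Multiply the $n$-periodic function $\hat x$ by a smooth product cutoff equal to one on $[0,n)^d$. On the cyclic group the result is $\hat y$, with $\|y\|_1\le C_d\|x\|_1$ and $\|y\|_2\le C_d\|x\|_2$. Apply Theorem 3.2 with $\rho$ uniform on $[0,n)^d$. ∎

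*Proof of Theorem 3.3.* Up to the sign convention for the transform, the column of the $j$th wavelet in level $l$ is
$$\frac{2^{l/2}}N\,\frac{(1-e^{\pi i\omega/2^l})^2}{1-e^{2\pi i\omega/N}}\,e^{2\pi ij\omega/2^l}.$$
Multiply it by $\varphi(\omega/2^k)$, where $\varphi$ is smooth, equals one for $\frac12\le|u|\le1$, and vanishes outside $\frac13\le|u|\le\frac32$. Regard the product as a function on $\mathbb Z_{2^{k+2}}$.

Its coefficients have $\ell^1$ norm at most $C2^{-k/2}2^{-|k-l|/2}$. For $l\le k$ this follows by expanding the square. For $l>k$ the square is $O(4^{k-l})$ in $C^2$, as a function of $\omega/2^k$.

Thus $Ux$ agrees on $W_k$ with some $\hat y_k$, where $\sum_k2^k\|y_k\|_2^2\le C\|x\|_2^2$. Writing $x^l$ for level $l$ of $x$, Cauchy–Schwarz gives
$$2^k\|y_k\|_1^2\le C\Big(\sum_l2^{-|k-l|/2}s_l\Big)\Big(\sum_l2^{-|k-l|/2}\|x^l\|_2^2\Big).$$
Apply Theorem 3.2 in each subsampled band, with failure probability $\eta2^{-k-1}$. Multiply by $|W_k|$ and sum over $k$. ∎

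*Proof of the lower bound in Remark 3.4.* Take $s_l$ disjoint blocks of length $q_l=\lfloor2^l/s_l\rfloor\ge4$ in level $l$. Place $\sqrt{\log q_l}$ at a random position of each block, and put $w=\sum s_l\log q_l$. Two independent such vectors have $\mathbb Ee^{\langle x,x'\rangle}\le e^{w/2}$. Hence there are $e^{w/4}$ of them with norm $\sqrt w$ and mutual distance at least $\sqrt{w/2}$. A volume comparison for their images gives $m\ge cw$. ∎

### 5.4 Lacunary chains

For the proof of Proposition 5.4 we may assume that $N$ is large.

Let $P$ be a $K$-cell at scale $s$. A *chain* of length $1$ is a uniform point of $P$, and it has no *digits*. Suppose that a chain $(\xi_1,\dots,\xi_{2^i})$ with digits $T_i=(\tau_0,\dots,\tau_{i-1})$ has been defined. Append a copy $(\xi'_j)$ that is conditionally independent given $T_i$, and add the digit $\tau_i=\xi_1'-3\xi_{2^i}$. Let $D_i$ be the support of $\xi_1$ given $T_i$.

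**Lemma 5.6.** *Let $0<\varepsilon\le\frac12$ and $\ell_0\ge\log(K/\varepsilon)$. A chain of length $l=2^k$ has the following properties.*

1. *Each term is uniform on $P$. Given $T_i$, each of the $l/2^i$ consecutive blocks of length $2^i$ has the form $(3^{j-1}d+c_j)_j$, with $c_j$ fixed and $d$ uniform on $D_i$.*
2. *With probability at least $1-\varepsilon$ the chain is* good*, meaning that $|D_i|\ge se^{-C\ell_02^i}$ for all $i\le k$.*
3. *The chain is determined by $k+1$ of its terms, and each good chain has probability at most $s^{-k-1}e^{C\ell_0l}$.*
4. *Let $n=2^i$ and $|\theta|=1$, and let $\varphi$ be the average of $\operatorname{Re}\theta\chi_\xi(\omega)$ over a block of length $n$. For real $t$,*
$$\mathbb E[e^{tn\varphi}|T_i]\le e^{t^2n/2}(1+w(\omega)),\qquad\int w^2\le4\cdot27^n/|D_i|,$$
*where $w\ge0$ depends only on $n$ and $D_i$.*

*Proof.* Given $T_i$, the pair $(\xi_1,\xi_1')$ is uniform on $D_i^2$ by induction. Fixing $\tau_i$ makes $\xi_1'$ a function of $\xi_1$. This proves 1, and shows that $\mathbb P(\tau_i|T_i)=|D_{i+1}|/|D_i|^2$.

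By (T1), $\tau_i$ takes at most $K^4|P|$ values. So outside an event of probability $\varepsilon2^{-i-1}$,
$$|D_{i+1}|/|P|\ge\varepsilon2^{-i-1}K^{-4}(|D_i|/|P|)^2.$$
Iterating gives 2.

The chain is determined by $\xi_1$ and the terms $\xi_{2^i+1}$, and its probability is $|P|^{-1}\prod_{i<k}|D_i|^{-1}$. This gives 3.

For 4, use $e^{ty}\le\cosh t\,(1+y\tanh t)$ for $|y|\le1$, and expand the product over the block. Sums of distinct powers of $3$ with coefficients in $\{0,\pm1\}$ are distinct. We may therefore take
$$w(\omega)=\sum_{0<|j|<3^n}|\hat\mu_{D_i}(j\omega)|.$$
Since $G$ is cyclic, the map $\omega\mapsto j\omega$ is at most $|j|$-to-one. Parseval's identity now bounds $\int w^2$. ∎

Call a set *$K$-structured* if it is contained in a disjoint union of $K$-cells at scale $s$ whose total size is at most $s$.

**Lemma 5.7.** *Let $\ell_0=2\log(K/\varepsilon)\le C\log N$, $M=3+\log N/\ell_0$ and $1\le b\le M$. Let $S$ be a random $K$-structured subset of a fixed set $F$ with $|F|\le e^us$, $u\ge1$. Then $1_S/s$ has a scheme of cost at most*
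$$C\big(\log N+b^{-1}u\log M+\varepsilon\Theta\big),$$
*with $\mathrm{err}_\ell\le Ce^{-c\ell}/s$ for $\ell\ge Cb\ell_0$.*

*Proof.* Discard the cells in which $S$ has density less than $\varepsilon$. The rest of $S$ is a disjoint union of $(K/\varepsilon)$-cells $P$. Choose one with probability $|P|/s$, and draw from it a chain of dyadic length $l_1\in[M,2M)$. Let $Y_1$ be this chain, or $*$ if no cell was chosen or the chain is not good. Let $Y_2$ be a uniform term of $Y_1$.

Let $x$ be the law of $Y_2$ on $G$, given $X$. Then $0\le x\le1_S/s$ and $\|1_S/s-x\|_2^2\le2\varepsilon/s$. Lemma 5.3 deals with the difference, so it remains to treat $x$.

By Lemma 5.6(3), $I(Y_1;X)\le C(u\log M+\log N)$. Also $I(Y_2;X)\le C\log N$. Apply Lemma 5.5 with $w_1=1/b$ and $w_2=1$, and put $g_\lambda=\mathbb E[\hat x|Z_\lambda]$. Using $Y_2$, at every $\omega$,
$$\mathbb P\big(|\hat x-g_\lambda|^2>\ell/\lambda\mid Z_\lambda\big)\le Ce^{-c\ell}. \tag{5.4}$$

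For $n=2^i\le l_1$, let $\Gamma_n$ be the set where $\mathbb E[w\,1\{|D_i|\ge se^{-C\ell_0n}\}\mid Z_\lambda]>1$. Then $\nu(\Gamma_n)\le e^{C\ell_0n}/s$. The same bound holds for $\Gamma_{2l_1}:=G$.

Let $\omega\notin\Gamma_n$. By convexity and Lemma 5.6(4), the average of $\operatorname{Re}\theta\chi_\xi(\omega)$ over $Y_1$ is conditionally subgaussian with variance proxy $C/n$. So (5.4) also holds there with the bound $Ce^{-c\ell n/b}$. Let $n_0$ be the least dyadic number that is at least $b$. Then, for $\ell\ge Cb\ell_0$,
$$\mathbb E\,\nu\{|\hat x-g_\lambda|^2>\ell/\lambda\}\le\frac Cs\Big(e^{C\ell_0n_0-c\ell}+\sum_{n\ge n_0}e^{C\ell_0n-c\ell n/b}\Big)\le\frac Cse^{-c\ell/2}.$$
Divide by $\lambda$ and sum over $\lambda\ge1$. ∎

### 5.5 Critical pairs

For $\theta\in\{\pm1,\pm i\}$, put
$$\beta(S,E)=\operatorname{Re}\theta\sum_{\xi\in S,\ \omega\in E}\chi_\xi(\omega).$$
Let $r\le1$ be dyadic and $L\ge e$. We call $(S,E)$ *$(r,L)$-critical* if $r\le\beta(S,E)/(|S||E|)\le2r$, if $r^2|S||E|\ge N/L$, and if
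$$\beta(S',E')\le\Big(\frac{|S'||E'|}{|S||E|}\Big)^{1/4}\beta(S,E)\qquad(S'\subset S,\ E'\subset E). \tag{5.5}$$
This notion is symmetric in $S$ and $E$. Applying (5.5) to the complement of a point gives
$$\operatorname{Re}\theta\hat\mu_S\ge r/4\ \text{ on }E,\qquad\operatorname{Re}\theta\hat\mu_E\ge r/4\ \text{ on }S. \tag{5.6}$$
By (5.6), Hölder's inequality and (T1),
$$\text{every }S'\subset S\text{ with }|S'|\ge\varepsilon|S|\text{ contains an }(L/\varepsilon r)^C\text{-cell at scale }|S|. \tag{5.7}$$

**Lemma 5.8.** *Suppose that $|S_0|\le s$ and $r_0^2\,\nu\{|\hat1_{S_0}|\ge r_0s\}\ge e^{-\ell}/s$. Then, for some $\theta$, there is an $(r,Ce^\ell)$-critical pair with $S\subset S_0$, $|S|=\alpha s$, $\alpha\ge ce^{-2\ell}$ and $r\ge cr_0\alpha^{-1/2}$.*

*Proof.* For some $\theta$ we have $\operatorname{Re}\theta\hat1_{S_0}\ge r_0s/2$ on a set $E_0$ with $r_0^2s|E_0|\ge Ne^{-\ell}/4$. Maximise $\beta(S,E)/(|S||E|)^{1/4}$ over non-empty subsets of $S_0$ and $E_0$. Compare the maximiser with $(S_0,E_0)$, and use $\beta(S,E)\le\sqrt{N|S||E|}$. ∎

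We also need an uncertainty principle for sampling errors. The underlying idea, that sums of operators with random commutation phases are nearly free, goes back to Speicher [19].

**Lemma 5.9.** *Let $0<\varepsilon\le\frac12$ and $\min(D,|S||E|/N)\ge(\varepsilon^{-1}\log N)^C$. Draw $D$ independent uniform points from each of $S$ and $E$, with empirical measures $p$ and $q$. Put $A=\sqrt D\operatorname{Re}\theta(\hat p-\hat\mu_S)$ and $B=\sqrt D\operatorname{Re}\theta(\hat q-\hat\mu_E)$. Let $\kappa=C\sqrt{\log(1/\varepsilon)}$. With probability at least $3/4$, the submatrix of the unitary Fourier matrix indexed by $\{A\ge\kappa\}\times\{B\ge\kappa\}$ has norm at most $C\varepsilon$.*

*Proof.* Regard $A$ as a multiplication operator and $B$ as a Fourier multiplier. Add $\gamma\operatorname{Re}\theta\hat\mu_S$ to $A$ and $\gamma'\operatorname{Re}\theta\hat\mu_E$ to $B$, where $\gamma,\gamma'$ are independent standard Gaussians. With probability at least $0.99$ this changes them by at most $3$.

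Let $\phi$ increase smoothly from $0$ to $1$ on $[\kappa-4,\kappa-3]$. Put $T=\phi(A)+\phi(B)$, $t=\varepsilon^{-1}\log2N$ and
$$\Phi=t^{-1}\log(e^t+\operatorname{tr}e^{tT})\ge\max(1,\|T\|).$$
Two non-zero projections satisfy $\|P+Q\|=1+\|PQ\|$. By Markov's inequality, it suffices to show that $\mathbb E\Phi\le1+C\varepsilon$.

By the Duhamel formula and Hölder's inequality, the third derivatives of $\Phi$ in the sup norm of $(A,B)$ are $O(t^2)$. Lindeberg's replacement therefore changes $\mathbb E\Phi$ by at most $Ct^2(\log N)^{3/2}/\sqrt D\le\varepsilon$, and leads to
$$A=\sum_{\xi\in S}g_\xi c_\xi,\qquad B=\sum_{\omega\in E}g'_\omega d_\omega .$$
Here the $g_\xi,g'_\omega$ are independent standard Gaussians, $c_\xi=|S|^{-1/2}\operatorname{Re}\theta M_\xi$ and $d_\omega=|E|^{-1/2}\operatorname{Re}\theta T_\omega$, where $M_\xi$ is a modulation and $T_\omega$ a translation.

For $0\le u\le t$, let $\Psi=e^{uT/2}/(\mathbb E\operatorname{tr}e^{uT})^{1/2}$. This is a unit vector in the Gaussian $L^2$ space of Hilbert–Schmidt matrices, and
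$$\frac d{du}\log\mathbb E\operatorname{tr}e^{uT}=\langle\Psi,T\Psi\rangle.$$
By Jensen's inequality it is enough to bound this by $1+C\varepsilon$. The Duhamel formula gives $\|\nabla\Psi\|\le Ct$. So $\Psi$ is within $\varepsilon$ of a polynomial of degree at most $n=Ct^2/\varepsilon^2$.

Write $A=a+a^*$ and $B=b+b^*$, where $a=\sum c_\xi\partial_\xi$ and $b=\sum d_\omega\partial'_\omega$. Let $Q_A=1\{a^*a\ge\varepsilon^2\}$, which preserves degree, and define $Q_B$ likewise.

At a fixed $\omega$, let $v$ be the variance of $A(\omega)$. There $a^*a$ is $v$ times the Hermite degree in $A(\omega)$. If $v\ge\varepsilon^2$, the range of $I-Q_A$ consists of functions independent of $A(\omega)$, and $\mathbb E\phi(A(\omega))\le\varepsilon^2$. If $v<\varepsilon^2$, then $A$ has norm at most $3\varepsilon$ on that range, and $\phi(A)\le A^2$. In both cases $\|\phi(A)^{1/2}(I-Q_A)\|\le3\varepsilon$. The same holds for $B$.

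It remains to show that $\|Q_AQ_B\|\le\varepsilon$ in degree at most $n$. Unit vectors in the two ranges can be written $a^*\Psi_1$ and $b^*\Psi_2$, where the $\Psi_j$ have degree at most $n$ and norm at most $1/\varepsilon$. Their inner product is
$$\sum_{\xi,\omega}\langle\partial'_\omega\Psi_1,\,c_\xi d_\omega\,\partial_\xi\Psi_2\rangle.$$
After commuting modulations with translations, it is an average of four terms of the form
$$\theta'(|S||E|)^{-1/2}\sum_{\xi,\omega}\chi_\xi(\pm\omega)\,\langle T_{\pm\omega}\partial'_\omega\Psi_1,\ M_{\pm\xi}\partial_\xi\Psi_2\rangle,\qquad|\theta'|=1 .$$
The matrix $(\chi_\xi(\omega))$ has norm $\sqrt N$. Hence each term is at most
$$\sqrt{N/(|S||E|)}\ \|\nabla\Psi_1\|\,\|\nabla\Psi_2\|\le\sqrt{N/(|S||E|)}\ n\varepsilon^{-2}\le\varepsilon.\qquad∎$$

**Proposition 5.10.** *Fix $r,L,\theta,|S|$ and $|E|$. There is a list of $\exp(Cr^{-2}\log L\log N)$ sets of size at most $L^C|S|$ such that, for every critical pair with these parameters, some member contains $c|S|$ points of $S$.*

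*Proof.* Put $R=1/r$ and $\ell=\log L$. We say that a step has *length* $h$ if, from the objects already *available* and without looking at the pair, one can guess a suitable outcome with probability at least $e^{-h}$. Lengths add. By (T5), a sample from a law $P$ that is suitable with probability $1/2$ has length at most $2\,\mathrm{KL}(P\|Q)+2$, for any available law $Q$.

There are at most $4^N$ pairs. So independent repetitions of a procedure of total length $h$ give a list of $CNe^h$ sets.

**Step I: finishing.** Suppose that $F$ and $F'$ are available, with $|F|\le e^u|S|$ and $|F'|\le e^v|E|$, where $u,v\ge1$. Suppose also that $\beta(S\cap F,E\cap F')\ge cr|S||E|$. We show that a further length $CuvR^2$ suffices.

By (5.5), $E'=E\cap F'$ has at least $c|E|$ points, and $\operatorname{Re}\theta\hat\mu_{E'}\ge c'r$ at $c|S|$ points of $S\cap F$. By Parseval, $|\hat\mu_{E'}|\ge c'r/4$ at no more than $CL|S|$ points.

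Sample $CuR^2$ points of $E'$. Each has relative entropy at most $Cv$ with respect to $\mu_{F'}$. Keep the points of $F$ where the empirical transform has modulus at least $c'r/2$. By Hoeffding's inequality, with probability at least $1/2$ this set has size at most $CL|S|$ and contains $c|S|$ points of $S$.

**Step II: shrinking.** Let $\ell_0=\log(LR)$ and $\ell'=\ell_0+\log(1/\varepsilon)$. Let $x$ be a measure of mass at most one which, apart from mass $\varepsilon r$, is a mixture of uniform measures on $e^{C\ell'}$-cells at scale $|S|$. Suppose that $x$ is supported in an available set of size at most $e^{u_0}|S|$. Suppose that $F'$ is available, with $|F'|\le e^u|E|$ and $C\ell'\le u\le\log N$.

We claim that a step of length
$$C\varepsilon^{-2}R^2\big(\ell'u+(\ell'+\log\log N)u_0\big) \tag{5.8}$$
gives $F''\subset F'$ with $|F''|\le e^{u/2}|E|$ and
$$\sum_{\omega\in E\cap F'\setminus F''}\big(\operatorname{Re}\theta\hat x(\omega)-r/4\big)\le C\varepsilon r|E|. \tag{5.9}$$

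Let $l$ be dyadic and about $cu/\ell'$. Draw $\lceil\varepsilon^{-2}R^2\rceil$ independent groups. In each, choose a cell from the mixture, draw digits for length $l$, and then draw $C\ell'$ conditionally independent chains with those digits. Replace the terms of a group by $*$ if no cell was chosen or the digits are not good. Parts 1–3 of Lemma 5.6 give the length (5.8).

Let $A$ be the average of $\operatorname{Re}\theta\chi_\xi$ over all terms, and put $F''=F'\cap\{A\ge r/4\}$. At every point $\mathbb E|A-\operatorname{Re}\theta\hat x|\le C\varepsilon r$, provided Lemma 5.6 is used with failure probability $\varepsilon r$. This gives (5.9) by Markov's inequality.

Now condition on the cells and digits. At most $e^{C\ell'l}|E|\le e^{u/4}|E|$ points have $w>r^2/64$ in some good group. At any other point, Lemma 5.6(4) with $t=r/4$ gives $\mathbb P(A\ge r/4)\le e^{-u}$. This proves the size bound.

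**Step III: the proposition with $LR$ in place of $L$.** Let $u_i=2^{1-i}\log N$ for $1\le i\le I$, where $u_I$ is about $C\ell_0$. Put $\varepsilon_i=c\min(i,I+1-i)^{-2}$. We follow the quantity
$$\Xi(F,F')=\beta(S\cap F,E\cap F')-\tfrac r4\big(|S\cap F||E|+|S||E\cap F'|\big),$$
which starts from $\Xi(G,G)\ge r|S||E|/2$.

Suppose first that $\ell_0\ge c\log\log N$. At stage $i$, shrink $F'$ by Step II with $x=1_{S\cap F}/|S|$, which (5.7) allows. Then shrink $F$ symmetrically. Each step lowers $\Xi$ by at most $C\varepsilon_ir|S||E|$. Since $u_0\le u_i$, the lengths sum to at most $CR^2\ell_0\log N$.

Suppose next that $\ell_0<c\log\log N$. By (5.7) and Lemma 5.1, all but $cr|S|$ points of $S$ split into $e^{C\ell_0}$-cells that lie in sets from the list of that lemma. Sample $CR^2$ of these cells. For some outcome, the average $x$ of their uniform measures satisfies $\sum_E|\hat x-\hat\mu_S|\le r|E|/8$. Guessing the corresponding sets has length $CR^2\ell_0\log N$, and gives $u_0\le2\sqrt{\log N}$. Keep $F=G$ in $\Xi$, and shrink $F'$ at every stage using this $x$. The lengths again sum to at most $CR^2\ell_0\log N$.

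In both cases we end with $\Xi\ge r|S||E|/4$ and $|F'|\le e^{C\ell_0}|E|$, and Step I applies. This proves the proposition when $R\le L^{C}$, for any fixed $C$.

**Step IV: $L\le R\le(\log N)^C$.**

(a) *Large cells.* Let $E'\subset E$ have at least $r|E|/8$ points. By (5.6) and (5.7), some $R^C$-cell $P\subset S$ has $|\hat\mu_P|\ge r/16$ on a fraction $r/16$ of $E'$. Half of those points split into at most $R^C$ cells $W_i$, each an $R^C$-cell at scale $|E|$.

Let $h_i$ be the conjugate phase of $\hat\mu_P$ on $W_i$. Then $\sum_P|\hat h_i|^2\ge R^{-C}|S||E|^2$. Averaging over $a\in P-P$ gives an $a$ with
$$N\|1_{W_i}*1_{W_j}\|_2^2\ge\sum_\xi|\hat h_i(\xi)|^2|\hat h_j(\xi+a)|^2\ge R^{-C}N|E|^3 .$$
So $W_i$ meets a translate of $W_j$ in $R^{-C}|E|$ points. Ruzsa's triangle inequality gives $|W_i-W_j|\le R^C|E|$. Hence $\bigcup W_i$ is an $R^C$-cell with at least $r|E'|/32$ points.

Repeating this, we find $CR\log R$ such cells whose union $E_0\subset E$ misses at most $r|E|/8$ points.

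(b) *Their differences.* Let $W$ be one of these $K$-cells, where $K=R^C$. We use the argument of Katz & Koester [15], in the form given by Sanders [18].

Put $\alpha_0=1$ and $\alpha_{i+1}=\alpha_i^2/2K$. Let $m_i$ be the minimum of $|W'+W|$ over $W'\subset W$ with $|W'|\ge\alpha_i|W|$. Since $|W|\le m_i\le K^2|W|$, some $i\le C$ has $m_{i+1}\ge R^{-1/8}m_i$. Take $W'$ attaining $m_i$, and put
$$V=W'+W,\qquad Y=\{t:|W'\cap(W'+t)|\ge\alpha_{i+1}|W|\}.$$
Then $Y\subset W-W$ and $|Y|\ge|W'|/2$. For $t\in Y$, the set $V\cap(V+t)$ contains $(W'\cap(W'+t))+W$, so it has at least $R^{-1/8}|V|$ points.

It follows that $\int|\hat1_V|^2\operatorname{Re}\hat\mu_Y\ge R^{-1/8}|V|$. Hence $|\hat\mu_Y|\ge R^{-1/8}/2$ on a set of measure at least $R^{-C}/|Y|$. By Lemma 5.8 and Step III, a length $CR^{1/2}\log N$ gives a set $F$ with
$$|F|\le R^C|W|,\qquad |F\cap(W-W)|\ge R^{-C}|W|.$$

Let $U_W=\{t:|F\cap(F+t)|\ge R^{-C'}|W|\}$, with $C'$ large. Consider points of $W$ whose differences avoid $U_W$. The translates of $F\cap(W-W)$ by these points lie in $2W-W$, and any two meet in fewer than $R^{-C'}|W|$ points. By inclusion–exclusion there are at most $R^C$ of them.

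Take the union $U$ of the sets $U_W$ over the cells from (a). After total length $CR^2\log N$ we have a symmetric set $U\ni0$ with $|U|\le R^C|E|$. Any subset of $E_0$ in which differences of distinct points avoid $U$ has at most $R^k$ points, where $k$ is an even absolute constant.

(c) *A bound on the dimension.* This part is a variant of the lemmas of Chang [9] and Bloom [4]. Let $n=\lceil\ell\rceil+6$ and $d=BR^2$, with $B$ a large constant.

We choose points $\omega_1,\dots,\omega_{nd}$ of $E$ in turn. Let $\Sigma_t$ be the set of combinations of at most $2kn$ of the points before $\omega_t$, with coefficients $\pm1,\pm2$. Let $F'_t$ be the set of $\omega$ such that $\omega$ or $2\omega$ lies in $U+\Sigma_t$. Then $|F'_t|\le R^{C\ell}|E|$. We claim that, for any fixed $\varepsilon>0$ and large enough $B$, some choice has $|E\setminus F_t'|\le\varepsilon|E|$ for some $t$.

Suppose not, and draw each $\omega_t$ uniformly from $E\setminus F_t'$. Split the functions $X_t=\operatorname{Re}\theta\chi_{\omega_t}$ into $n$ blocks of length $d$. In block $j$, let $Z_j=d^{-1/2}\sum X_t$, and let $e_k$ be the $k$th elementary symmetric polynomial of the $X_t$. By Newton's identities,
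$$k!\,d^{-k/2}e_k\ge Z_j^k/2-C_k.$$
Hence $q_j=1+k!\,d^{-k/2}e_k/(2C_k)$ satisfies $q_j\ge\frac12+c_kZ_j^k$.

The product $q=\prod q_j$ has constant term $1$, and its other coefficients are at most $R^{-k}$. Differences of its frequencies avoid $U$. Therefore
$$\int q\,|\hat1_{E_0}|^2\le2|E_0|.$$
By (5.6), $|\hat1_{E_0}|\ge r|E|/8$ on $S$. So the average of $q$ over $S$ is at most $128L$, and the average of $\sum_j\log q_j$ is at most $\ell+5$.

On the other hand, $Z_j$ is a martingale of variance at most one, plus $\sqrt d$ times the block average of $\operatorname{Re}\theta\hat\mu_{E\setminus F_t'}$. By (5.6), this average has mean at least $r/4$ on $S$. By (5.5), it therefore exceeds $r/8$ on a fraction $c_\varepsilon$ of $S$. For large $B$, the expected average of $\log q_j$ over $S$ is thus at least $1$. This contradicts $n>\ell+5$, and proves the claim.

Guessing the points has length $CR^2\ell\log N$. Apply (a)–(c) also with $S$ and $E$ exchanged. By (5.5), Step I then applies with $u,v\le C\ell\log R\le C(\log\log N)^2$.

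**Step V: $R\ge(L\log N)^C$.** Take samples $p,q$ as in Lemma 5.9, with $D=C\ell R^2$. This has length $CD\log N$. Call the samples *typical* for a pair $(S,E)$ if the following conditions hold.

- $|\hat p-\hat\mu_S|\le r/16$ on all but a fraction $\varepsilon_0$ of $E$, and $|\hat q-\hat\mu_E|\le r/16$ on all but a fraction $\varepsilon_0$ of $S$. Here $\varepsilon_0$ is a small constant.
- The unitary Fourier submatrix on $\{\operatorname{Re}\theta(\hat p-\hat\mu_S)\ge r/16\}\times\{\operatorname{Re}\theta(\hat q-\hat\mu_E)\ge r/16\}$ has norm at most $1/4L$.

By Hoeffding's inequality and Lemma 5.9, this happens with probability at least $1/2$.

Take the first pair $(S^*,E^*)$ with the given parameters for which the samples are typical. Put
$$F=\{|\hat\mu_{E^*}|\ge r/8\},\qquad F'=\{|\hat\mu_{S^*}|\ge r/8\}.$$
Their sizes are at most $64L|S|$ and $64L|E|$. If $|S\cap F|\ge\varepsilon_0|S|$, we are done. If $|E\cap F'|\ge\varepsilon_0|E|$, then Step I applies to $G$ and $F'$.

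Otherwise, remove $F$, $F'$ and the exceptional points of the first condition from $S$ and $E$. By (5.5), the remaining pair has $\beta\ge r|S||E|/2$. Its Fourier submatrix thus has norm at least $1/(2\sqrt L)$. By (5.6), it lies inside the submatrix in the second condition for $(S^*,E^*)$. This is a contradiction.

Steps III, IV and V cover all values of $R$. ∎

### 5.6 Two covering estimates

Call $x$ and $y$ *$(r,\gamma)$-close* if $r^2\nu\{|\hat x-\hat y|>r\}\le\gamma$. Part 1 of the next lemma is Maurey's sampling argument.

**Lemma 5.11.** *Let $\pi$ be a probability on $F\cup\{*\}$. Let $\mathcal X$ be a finite set of probabilities $p$ on $F\cup\{*\}$ with $\mathrm{KL}(p\|\pi)\le\Delta$. Let $r\le2$ and $\ell\ge1$.*

1. *$\mathcal X$ splits into $\exp(C\Delta r^{-2}\log N+C)$ classes of $(r,0)$-close measures.*
2. *Suppose also that $\pi$ and all $p$ are at most $1/s$ on $F$, and that $\int|\hat1_F|^3\le e^{-\kappa}s^2$ with $1\le\kappa\le\log N$. Then $\mathcal X$ splits into $\exp(C\Delta r^{-2}(\ell/\kappa)\log N+C)$ classes of $(r,e^{-\ell}\Delta/s)$-close measures.*

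*Proof.* After adjusting constants, it suffices to bound the size of a family in which no two measures are close. We attach disjoint events to its members, each of probability at least $1/2$ under $n'$ independent samples from that member. By (T5), the family then has at most $e^{2n'\Delta+2}$ members.

For part 1, take $n'=Cr^{-2}\log N$. The event is that the empirical transform is everywhere within $r/2$ of $\hat p$. This also proves part 2 when $\ell\ge c\kappa$. Assume from now on that $\ell<c\kappa$.

Put $\sigma=e^{-\kappa}$. Each equation $\pm\xi_1\pm\xi_2\pm\xi_3=a$ has at most $\sigma s^2$ solutions in $F$. Also $\|p-\pi\|_2^2\le4\Delta/s$. The first fact and the Schur test give $\int|\hat p-\hat p'|^4\le\sigma\|p-p'\|_2^2$. So all pairs are close if $r^2\ge\sqrt\sigma$, and we may assume $r^2<\sqrt\sigma$.

Let $A$ be the empirical transform of $D=C\ell r^{-2}$ samples from $p$. Put $\Phi=\phi((A-\hat p)/r)$, where $\phi:\mathbb C\to[0,1]$ is smooth and even, vanishes for $|z|\le\frac14$, and equals one for $|z|\ge\frac12$. At each point, $\mathbb P(|A-\hat p|>r/4)\le\varepsilon:=ce^{-2\ell}$.

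Let $P$ be the projection onto functions with spectrum in $F$, and put $T=P(\Phi-\mathbb E\Phi)P$. We claim that
$$\mathbb ET^2\preceq C(\sigma+1/D)I\preceq C\sqrt\sigma\,I. \tag{5.10}$$
Fix a unit vector $v$, and let $\mathbb E_j$ average over the $j$th sample $\xi_j$. Hoeffding's decomposition bounds the variance of $P\Phi v$ by
$$\sum_j\mathbb E\|(\mathbb E[\Phi|\xi_j]-\mathbb E\Phi)v\|^2+\sum_{i<j}\mathbb E\|(I-\mathbb E_i)(I-\mathbb E_j)P\Phi v\|^2 .$$
Each sample moves the argument of $\phi$ by $O(D^{-1/2})$. Since $\nabla\phi$ is odd, Lindeberg's replacement gives $\mathbb E\nabla\phi=O(D^{-1/2})$. Taylor's formula then gives $\mathbb E[\Phi|\xi_j]-\mathbb E\Phi=O(1/D)$. So the first sum is $O(1/D)$.

In the second sum, expand to second order in the samples $i$ and $j$. The remainders are $O(D^{-3/2})$, and contribute $O(1/D)$ in total. What survives is a bounded number of terms $D^{-1}P(\chi_{\pm\xi_i}\chi_{\pm\xi_j}h)$, where $\|h\|\le C$ and $h$ is independent of $\xi_i,\xi_j$. Each has mean square at most $C\sigma/D^2$, because $\mathbb P(a\pm\xi_i\pm\xi_j\in F)\le\sigma$ for all $a$. This proves (5.10).

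Let $\Pi=1\{T>\varepsilon\}$. Then $\Pi\preceq T^2/\varepsilon^2$, and so
$$\|\mathbb E\Pi\|\le\sigma^{1/4},\qquad\|(I-\Pi)P\Phi^{1/2}\|^2\le2\varepsilon .$$

Take $n=C\log N/\kappa$ independent batches, giving $A_k$, $\Phi_k$ and $\Pi_k$. Let $E=\{|\hat p-\hat\pi|>r/2\}$. The event attached to $p$ is that
$$\Big\|\sum_k\Pi_k\Big\|<\frac n4,\qquad\frac1n\sum_k\nu\big(E\cap\{|A_k-\hat p|>r/4\}\big)\le4\varepsilon\,\nu(E).$$
By (T4) and Markov's inequality, it has probability at least $1/2$.

Suppose that one sample lies in the events of two measures $p,p'$ that are not close. Put $y=\hat p-\hat p'$. By symmetry we may assume that $W=E\cap\{|y|>r\}$ has at least half the measure of $\{|y|>r\}$. Then $\nu(W)\ge ce^{-\ell}\nu(E)$. The unit vector $v$ proportional to $1_W\,y/|y|$ satisfies
$$\|Pv\|\ge|\langle v,y\rangle|/\|y\|\ge ce^{-\ell/2}.$$
At points of $W$ where $|A_k-\hat p|\le r/4$, we have $\Phi_k'=1$. Hence, for at least half of the indices $k$,
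$$\|(I-\Pi_k')Pv\|\le\sqrt{2\varepsilon}+\sqrt{C\varepsilon e^\ell}\le\|Pv\|/2.$$
This gives $\|\sum\Pi_k'\|\ge3n/8$, a contradiction. ∎

**Lemma 5.12.** *For $r\le2$ and $\ell\ge1$, the vectors $1_S/s$ with $|S|\le s$ split into $\exp(C\ell r^{-2}\log N)$ classes of $(r,e^{-\ell}/s)$-close vectors.*

*Proof.* Start with $S_0=S$. While $1_{S_0}/s$ is not $(r,e^{-\ell}/s)$-close to zero, apply Lemma 5.8 and Proposition 5.10, and delete the resulting set from $S_0$. One step deletes at least $c\alpha s$ points, using a set of size at most $e^{C\ell}\alpha s$ and of code length at most $C\alpha\ell r^{-2}\log N$.

The union $F$ of these sets therefore has size at most $e^{C\ell}s$, and there are $\exp(C\ell r^{-2}\log N)$ possibilities for it. Classify $1_{S\cap F}/s$ by Lemma 5.11(1), with $\pi=\frac12(\mu_F+\delta_*)$ and $\Delta=C\ell$. Vectors with the same data are $(3r,18e^{-\ell}/s)$-close. Adjusting $r$ and $\ell$ finishes the proof. ∎

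### 5.7 Containers

Let $\mathcal S$ be a family of sets of size at most $s$ that is closed under taking subsets.

**Lemma 5.13.** *Fix $F_0\subset G$, $r>0$, $\ell\ge1$ and a* price *$\mathcal P\ge c\log\log N$. Assume the following for all $s'\in[ce^{-4\ell}s,s]$, $r'\le2$ and $\ell'\ge1$. The vectors $1_{S'}/s'$, with $S'\subset F_0$ and $|S'|\le s'$, split into $\exp(\ell'\mathcal P/r'^2)$ classes of $(r',e^{-\ell'}/s')$-close vectors.*

*Let $S\in\mathcal S$ lie in $F_0$ and satisfy*
$$\big\|(|\hat1_S|/s-r)_+\big\|_{L^2}>e^{-\ell}/\sqrt s .$$
*Then there are $\alpha\ge ce^{-4\ell}$ and a union $F$ of at most $e^{C\ell}$ members of $\mathcal S$ such that $|S\cap F|\ge c\alpha s$. The set $F$ has code length at most $C\alpha\ell r^{-2}\mathcal P$.*

*Proof.* Let $\|f\|_{(\tau)}$ be the largest $L^2$ norm of $f$ on a set of measure $\tau$. For some $\tau$ with $N\tau$ dyadic,
$$\|\hat1_S/s\|_{(\tau)}\ge\max\big(r\sqrt\tau,\ e^{-\ell}/\sqrt{2s}\big).$$
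Choose $S'\subset S$ maximising $\|\hat1_{S'}\|_{(\tau)}/|S'|^{1/4}$. Let $\alpha$ be the least dyadic number with $|S'|\le s':=\alpha s$, and put $f=\hat1_{S'}/s'$. Parseval's identity gives $\alpha\ge ce^{-4\ell}$, and
$$\|f\|_{(\tau)}\ge c\max\big(r\alpha^{-1/2}\sqrt\tau,\ e^{-\ell}/\sqrt{s'}\big).$$

Put $r'=c'r\alpha^{-1/2}\le1$, with $c'$ small. Record $\alpha$, $\tau$, and the class of $1_{S'}/s'$ for each pair $(2^jr',\,2\ell+j+C)$ with $j\ge0$ and $2^jr'\le2$. This has the stated code length. The transform $f''$ of the first vector with the same record satisfies $\|f-f''\|_{(\tau)}\le\|f\|_{(\tau)}/4$.

Choose a unit vector $h$, supported on a set of measure $\tau$, with $\langle f'',h\rangle=\|f''\|_{(\tau)}$. The sequence $y_\xi=\operatorname{Re}\langle\chi_\xi,h\rangle$ has $\|y\|_2\le1$ and $\sum_{S'}y_\xi\ge\|\hat1_{S'}\|_{(\tau)}/2$.

Let $F_1=\{y\ge ce^{-\ell}/\sqrt s\}$. It has at most $Ce^{2\ell}s$ points, and $\sum_{S'\cap F_1}y_\xi\ge\|\hat1_{S'}\|_{(\tau)}/4$. By the choice of $S'$, it follows that $|S'\cap F_1|\ge|S'|/256$.

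Finally, choose members of $\mathcal S$ inside $F_1$ greedily, as long as each adds $\alpha s/1024$ new points. Their union is the required $F$. ∎

A *$u$-container* is a union of at most $e^{C_1u}$ members of $\mathcal S$, where $C_1$ is a large constant. Fix $C_0$ much larger than $C_1$. Call a set *$\kappa$-unstructured* if its size is at most $s$ and its energy $\mathcal E$ is at most $e^{-C_0\kappa}s^3$. If $\mathcal S$ consists of such sets and $u\le\kappa$, then every $u$-container satisfies
$$\int|\hat1_F|^3\le e^{-C_0\kappa/4}s^2. \tag{5.11}$$

Call $S$ *$(\lambda,\ell)$-quiet* if
$$\big\|\big(|\hat1_S|/s-\sqrt{\ell/\lambda}\big)_+\big\|_{L^2}\le e^{-\ell}/\sqrt s .$$

**Lemma 5.14.** *Let $1\le\kappa_0\le\kappa$ be dyadic, and put $u(\ell)=\max(\ell,\kappa_0)$. Assume one of the following:*

* *$\kappa_0=\kappa$;*
* *$\log2\kappa\le\kappa_0$, $\kappa\le\log N$, and $\mathcal S$ consists of $\kappa$-unstructured sets.*

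*For a random $S\in\mathcal S$ there are variables $Z_\lambda$, $\lambda\ge1$, of cost at most $C\log N$, and sets $S_{\lambda,u}\subset S$ increasing in $\lambda$, with two properties. Each $S_{\lambda,u}$ lies in a $u$-container determined by $Z_\lambda$. For every dyadic $\ell\in[1,\kappa]$, the set $S\setminus S_{\lambda,u(\ell)}$ is $(\lambda,\ell)$-quiet.*

*Proof.* Each point of $S$ carries a rank $v$, which is either $\infty$ or a dyadic number in $[\kappa_0,\kappa]$. All ranks start at $\infty$. Put
$$\gamma_v=\min(1,v/\kappa),\qquad b_v=c\gamma_v^{1/4},$$
so that $\sum b_v\le1$. The points of finite rank $v$ will always lie in a known $v$-container.

Fix a time $\lambda$. Suppose that for some $\ell$ and some $v>u(\ell)$, the set $S^v$ of points of rank $v$ satisfies
$$\big\|\big(|\hat1_{S^v}|/s-b_v\sqrt{\ell/\lambda}\big)_+\big\|_{L^2}>b_ve^{-\ell}/\sqrt s.$$
Apply Lemma 5.13 with exponent $\ell+\log(1/b_v)\le Cu(\ell)$, and give the points of $S^v\cap F$ the rank $u(\ell)$. Repeat until no such move is possible, and then pass to time $2\lambda$.

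The price in this application is $C\gamma_v\log N$. For $v=\infty$ this is Lemma 5.12. For finite $v$, take $F_0$ to be the known container. Then use Lemma 5.11(2) and (5.11), with $\pi=e^{-C_1v}/2s$ on $F_0$ and $\Delta=Cv$.

There are at most $e^{Cu}$ moves into ranks up to $u$. So the sets used in those moves form a $u$-container, if $C_1$ is large. Let $S_{\lambda,u}$ be the set of points of rank at most $u$ at the end of time $\lambda$. Quietness follows from the triangle inequality.

Let $Z_\lambda$ record all moves up to time $\lambda$. A move at time $\lambda$ has code length at most
$$C\alpha\lambda b_v^{-3}\gamma_v\log N\le C\alpha\lambda\gamma_v^{1/4}\log N.$$
The numbers $\alpha$ for moves out of a given rank sum to at most $C$. Since $\sum_v\gamma_v^{1/4}\le C$, rule (S1) gives the cost. ∎

**Lemma 5.15.** *In Lemma 5.14, fix $u$ and a set $\mathcal L$ of exponents with $u(\ell)=u$. Suppose that every random member of $\mathcal S$ inside a fixed $u$-container has a scheme of cost at most $\Theta'$, with $\mathrm{err}_\ell\le Ce^{-c\ell}/s$ for $\ell\in\mathcal L$.*

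*Let $0<a\le1$. After adding to $(Z_\lambda)$ information of cost $C(\Theta'+1)/a+Ca\Theta$, the vector $1_S/s$ has approximations with $\mathrm{err}_\ell\le Ce^{-c\ell}/(as)$ for $\ell\in\mathcal L$, at the threshold $16\ell/\lambda$.*

*Proof.* Cut the times greedily into at most $1+1/a$ intervals $[\lambda_-,\lambda_+]$, within each of which $S_{\lambda,u}$ grows by at most $as$ points. The last interval is unbounded. One bit at each time announces the cuts. During an interval, use the decomposition
$$S=S_{\lambda_-,u}\ \cup\ (S_{\lambda_+,u}\setminus S_{\lambda_-,u})\ \cup\ (S\setminus S_{\lambda_+,u}).$$

For the first set, use the assumed scheme conditionally on $\lambda_-$ and the container. Both are known by then.

The second set has at most $as$ points. By the definition of $\Theta$ and (S2), it has a scheme of cost at most $2a^2\Theta$ and error at most $2ae^{-\ell}/s$.

Approximate the transform $f$ of the third set, divided by $s$, by zero. Quietness gives
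$$\sum_{\lambda\le\lambda_+}\lambda^{-1}\nu\{|f|^2>4\ell/\lambda\}\le Ce^{-2\ell}/s.$$
Sum these bounds over the intervals. ∎

**Lemma 5.16.** *Let $1\le\ell\le\kappa\le\log N$, and let $u$ lie between $\max(\ell,\log2\kappa)$ and twice this number. Suppose that $|F|\le e^{Cu}s$ and $\int|\hat1_F|^3\le e^{-\kappa}s^2$. For a random $S\subset F$ with $|S|\le s$, the vector $1_S/s$ has a scheme of cost at most $C\sqrt{\ell/\kappa}\,\log N$ with $\mathrm{err}_\ell\le Ce^{-\ell}/s$.*

*Proof.* Let $Y$ have conditional law $1_S/s$, so that $I(Y;X)\le Cu$. Lemma 5.5 gives variables $W_t$ of cost at most $Cu$. Let $\pi_t$ be the law of $Y$ given $W_t$.

At a time $\lambda>\ell$, put $r^2=\ell/4\lambda$, and take dyadic numbers
$$t\approx\lambda\log N/\kappa,\qquad t'\approx C\lambda\log N/\ell.$$
At each point, $|\hat1_S/s-\hat\pi_{t'}|>r$ has probability at most $N^{-2}\le e^{-\ell}/s$. Put $\Delta_\lambda=\mathrm{KL}(\pi_{t'}\|\pi_t)$. The chain rule for mutual information gives
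$$\sum_\lambda\mathbb E\Delta_\lambda\le Cu\log(2\kappa/\ell).$$

At time $\lambda$, reveal $W_t$, the integer $\lceil\lambda\Delta_\lambda\rceil$, and the class of $\pi_{t'}$ in Lemma 5.11(2), applied with $\pi=\pi_t$ and exponent $3u$. Approximate by a fixed member of that class. The error is at most $C(e^{-\ell}+u^2e^{-3u})/s$.

Since $u\le C\ell\log(2\kappa/\ell)$, the cost is at most
$$C\,\frac u\kappa\cdot\frac u\ell\,\log(2\kappa/\ell)\,\log N\le C\sqrt{\ell/\kappa}\,\log N.\qquad∎$$

### 5.8 Proof of Proposition 5.4

Fix a small $a>0$, and let $N$ be large in terms of $a$. Constants written $C$ or $c$ do not depend on $a$. Let $1\le\kappa\le\log N$ be dyadic. We show that $1_S/s$ has a scheme with
$$\mathrm{cost}\le C_a\log N+Ca\Theta,\qquad\mathrm{err}_\ell\le a^{-C}e^{-c\ell}/s. \tag{5.12}$$

**Step I: (5.12) holds for $\ell\le\kappa$ if $S$ is $\kappa$-unstructured.** Apply Lemma 5.14, with $\kappa_0\ge1$ the least dyadic number that is at least $\log2\kappa$. For each $\ell$, apply Lemmas 5.15 and 5.16 with the parameter
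$$a_\ell=a\big((\ell/\kappa)^{1/4}+1/\ell\big).$$
We have $\sum a_\ell\le Ca$, $\sum\sqrt{\ell/\kappa}/a_\ell\le C/a$ and $1/a_\ell\le\ell/a$. Rule (S2) restores the threshold, and (5.12) follows.

**Step II: (5.12) holds for $\ell\ge\kappa$ if $S$ is $e^{C\kappa}$-structured.** Take $\varepsilon=a^4$ in Lemma 5.7, with $\ell_0$ and $M$ as defined there. Let $\ell_1$ be dyadic and about $C\ell_0\log M$.

For $\ell\ge\ell_1$, use Lemma 5.7 with $F=G$ and $b=\log M$.

For $C\ell_0\le\ell\le\ell_1$, use Lemma 5.14 with both parameters equal to $\ell_1$. Then use Lemma 5.15 with parameter $a^2$. Its hypothesis is supplied by Lemma 5.7 with $b=1$, which gives
$$\Theta'\le C(\log N+\ell_0\log^2M+a^4\Theta)\le C(\log N+a^4\Theta).$$
The total cost is at most $C_a\log N+Ca^2\Theta$. Oversampling by $C\log(1/a)$ extends the range of exponents to all $\ell\ge\kappa$.

**Step III: (5.12) holds for all $S$ and $\ell$.** For $\ell>\log N$, it is enough to apply Lemma 5.5 to a random point of $S$ and oversample by a constant.

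For $\kappa=1,2,4,\dots$ up to $\log N$, remove $e^{C\kappa}$-cells from $S$ by (T1) until the remainder is $\kappa$-unstructured. Let $T_\kappa$ be the part removed so far. Cut the values of $\kappa$ into at most $1+1/a$ intervals $[\kappa_-,\kappa_+]$, within each of which $T_\kappa$ grows by at most $as$ points. Reveal the cuts at time $1$, and condition on them.

For the exponents in $[\kappa_-,\kappa_+]$, write
$$S=T_{\kappa_-}\ \cup\ (T_{\kappa_+}\setminus T_{\kappa_-})\ \cup\ (S\setminus T_{\kappa_+}).$$
Apply Step II to the first set and Step I to the third, with $a^2$ in place of $a$. The second set has a scheme of cost at most $2a^2\Theta$. Summing over the intervals gives (5.12).

**Step IV: absorption.** Oversampling by $C\log(1/a)$ makes every error at most $e^{-\ell}/s$. By the definition of $\Theta$,
$$\Theta-1\le C_a\log N+Ca\log(1/a)\,\Theta .$$
Choose $a$ so that $Ca\log(1/a)\le1/2$. Since $\Theta$ is finite, $\Theta\le C\log N$. ∎
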